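\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\integer{\mathbb{Z}}
\def\PPP{\mathbb{P}}
\def\EEE{\mathbb{E}}
\def\QQQ{\mathbb{Q}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cond{\mathbf{c}}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\MM{\mathcal{M}}
\def\UU{\mathcal{U}}
\def\ZZ{\mathcal{Z}}
\def\tr{\mathrm{tr}\,}
\def\D{\mathrm{d}}

\begin{document}

\title[The Poisson Lorentz gas as a reversible random walk]{The Poisson Lorentz gas as a reversible random walk: Transience and scaling limit at fixed density}
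\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Lorentz gas with unit balls centered at the points of a Poisson process in $\real^d$, $d\ge 3$, at small but fixed density $\rho$. We show that its trajectory, observed at suitable random times, is exactly a reversible random walk on the scatterers. We deduce that, outside an event of small probability, the particle is transient and $X_t/\sqrt t$ has an isotropic Gaussian limit of variance $\sigma^2\in[c/\rho,\infty]$, where $\sigma=\infty$ means divergence in probability. We do not prove that $\sigma$ is finite.
\end{abstract}

\maketitle

\section{Introduction}

A Lorentz gas is a point particle moving at unit speed in $\real^d$ and reflected elastically by fixed convex scatterers. Writing $X_t$ for its displacement, the gas is called transient if $|X_t|\to\infty$, and diffusive if, for random initial data, $X_t/\sqrt t$ has a nondegenerate Gaussian limit. The periodic case is the best understood: Bunimovich and Sinai \cite{BS} proved in 1981 that a planar periodic gas with bounded free flights is diffusive.

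In this paper, $d\ge3$, the scatterers are the unit balls centered at the points of a Poisson process of small intensity $\rho$, and we let $t\to\infty$ while $\rho$ stays fixed.

This system is hyperbolic and discontinuous, and it preserves an infinite measure. Discontinuities are the reason for requiring characteristic functions to be bounded multipliers on anisotropic Banach spaces. Baladi \cite{Ba} obtained such a bound in every dimension, and she listed billiards in arbitrary dimension and renewal methods for infinite measures among the intended applications. Both topics meet in the Poisson gas. However, the norm of the multiplier is paid at each discontinuity, so that a spectral gap also requires a bound on the number of discontinuities which meet at a point. For $d\ge3$, such a complexity bound is a hypothesis even in the periodic result of B\'alint and T\'oth \cite{BT} (see also \cite[Problem 8.12]{DL}). In the Poisson gas, moreover, the balls overlap and the flights are unbounded.

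\smallskip

Earlier work on nonperiodic gases follows two lines.

The ``kinetic'' line lets $\rho\to0$. Gallavotti \cite{Ga}, Spohn \cite{Sp}, and Boldrighini, Bunimovich and Sinai \cite{BBS} showed that any fixed number of flights is then described by a Markov process. For $d=3$, Lutsko and T\'oth \cite{LT} extended this to $o(\rho^{-2}|\log\rho|^{-2})$ flights and deduced an invariance principle in the joint limit. They single out the limit at fixed density as the main open problem of the subject, and they explain why recollisions put it beyond their coupling.

The ``hyperbolic'' line keeps the density fixed, for planar gases with disjoint scatterers and bounded flights. Lenci \cite{Le} studied recurrence, and Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} treated local perturbations of periodic gases. Aimino and Liverani \cite{AL} conjectured that a random gas is a walk in random environment with weak memory, and they proved this for one-dimensional models. Their program is the closest to what we do.

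\smallskip

We show that the memory can be removed altogether: At suitable random times, the Poisson gas is exactly a random walk among symmetric conductances (Proposition~\ref{renew}). {\it Our main result, Theorem~\ref{main}, states that for every $d\ge 3$ and all small $\rho$, outside an event of small probability, the gas is transient, and $X_t/\sqrt t$ either has an isotropic Gaussian limit of variance at least $c/\rho$ or tends to infinity.} Thus the gas is neither localized nor subdiffusive, and the central limit theorem holds as soon as $\EEE|X_t|^2=O(t)$ along one sequence of times. We fall short of the full diffusion conjecture, since we do not exclude the second alternative (Remark~\ref{short}).

The proof uses no complexity bound and no growth lemma. The estimates on singularities only use invariance of the Liouville measure. Several ingredients are borrowed. The product sets are in the spirit of Young \cite{Yo}, but they are made symmetric in time. Trajectories are found by convex minimization, as in \cite{BFK}, and they are compared by a nonlinear version of the quadratic form of \cite{LW}. Their weights are given by a determinant formula of the type in \cite{MM}. Regeneration for chains with summable memory goes back to \cite{La,Be}, and we realize it by random bonds as in \cite{ES}. The last step adapts the theory of Kipnis and Varadhan \cite{KV,DFGW} to jumps which need not have a second moment.

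\section{Cuts: A time-symmetric version of Young's horseshoe}

We single out times at which the past of one orbit can be glued to the future of another. The definition only involves the sequence of scatterers, and it is invariant under time reversal.

\subsection{Basic notation}

Let $d\ge3$, let $\omega\subset\real^d$ be a Poisson process of intensity $\rho$, and let $B(z)$ be the closed unit ball with center $z$. The particle starts at the origin with a uniformly distributed unit velocity, and it is reflected by $\bigcup_{z\in\omega}B(z)$. (It stays at rest if the origin is covered.) We write $\PPP$ for the joint law of $\omega$ and the velocity. Throughout, $\rho$ is small enough, $C$ denotes constants which depend only on $d$ unless otherwise stated, and
$$
L=\rho^{-1/2}\,,\qquad \theta=L^{-1/3}\,,\qquad \lambda=\theta^{-1/20}\,.
$$

A collision is a triple $(s,q,v)$, where $s\in\omega$, the point $q\in\partial B(s)$ lies in no other ball, and $v$ is a unit vector with $\langle v,q-s\rangle>0$. For almost every $\omega$, the collision map and time reversal are defined almost everywhere, and they preserve the $\sigma$-finite measure $\D\mu_\omega=\langle v,q-s\rangle\,\D q\,\D v$. The {\it itinerary} of an orbit $(s_k,q_k,v_k)_{k\in\integer}$ is the sequence $(s_k)$. We put
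$$
n_k=q_k-s_k\,,\qquad c_k=\langle v_k,n_k\rangle\,,\qquad \tau_k=|q_{k+1}-q_k|\,,
$$
and we let $\chi_k$ be the distance from the flight $[q_k,q_{k+1}]$ to the balls other than $B(s_k)$ and $B(s_{k+1})$.

For $\varepsilon\in(0,1)$, to be chosen later, set
$$
h=\varepsilon/\rho\,,\qquad \Lambda_x=hx+[0,h)^d\quad(x\in\integer^d)\,,\qquad \nu=\rho h^d=\varepsilon h^{d-1}\,.
$$
On pairs ($\omega$, collision), taken modulo translations by $h\integer^d$, the measure
$$
\mu(A)=\nu^{-1}\,\EEE\,\mu_\omega(A\cap\{s_0\in\Lambda_0\})
$$
is invariant, and its mass lies in $[C^{-1},C]$. Its suspension under $\tau_0$ describes a particle started at a uniformly chosen uncovered point of $\Lambda_0$. Under $\mu$, the length $\tau_0$ is exponential, with mean of order $1/\rho$. Given the flight, the remaining centers form a Poisson process outside its $1$-neighborhood, so that $\{\chi_0<t\}$ requires a center in a shell of volume at most $Ct(1+\tau_0)$. Therefore
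\begin{equation}\label{flux}
\mu\bigl(\min(c_0,\tau_0,\chi_0)<t\bigr)\le Ct\,,\qquad 0<t\le1\,.
\end{equation}

\subsection{The local objects: Paths over a word}

\begin{definition}[Turns, steps, and words]\label{turn}
For $z,y\in\omega$, write $z\nearrow y$ if $|y-z|\ge L$, the angle between $y-z$ and the basis vector $e_1$ is at most $\pi/10$, and no third center lies within distance $3$ of $[z,y]$. An index $k$ in a sequence of centers is a {\it turn} if $s_k\nearrow s_{k-1}$ and $s_k\nearrow s_{k+1}$.

A {\it step} is a sequence $(s_a,\dots,s_b)$, with consecutive terms distinct, so that $s_a\nearrow s_{a+1}$, $s_b\nearrow s_{b-1}$, and no index strictly between $a$ and $b$ is a turn. It is {\it simple} if $b=a+2$. A {\it word} is a concatenation of steps, the last center of each being identified with the first center of the next. The indices where steps begin or end are its {\it joints}. A single center counts as an empty word.
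\end{definition}

Let $\UU$ be the set of unit vectors making an angle at most $\pi/8$ with $e_1$.

\begin{definition}[Paths]\label{path}
A {\it path} over a word $(s_a,\dots,s_b)$ consists of points $q_k=s_k+n_k\in B(s_k)$, with $n_a,n_b\in\UU$, of vectors $|v_k|\le1$, and of numbers $\tau_k,c_k\ge0$, so that
\begin{align*}
q_{k+1}-q_k&=\tau_kv_k\,,&\tau_k(1-|v_k|)&=0\qquad(a\le k<b)\,,\\
v_k-v_{k-1}&=2c_kn_k\,,&c_k(1-|n_k|)&=0\qquad(a<k<b)\,.
\end{align*}
We put $c_a=\langle v_a,n_a\rangle$ and $c_b=-\langle v_{b-1},n_b\rangle$, and we define $\chi_k$ as above. The {\it roughness} of the path on a step $(s_{a'},\dots,s_{b'})$ is
$$
\beta=\sum_{a'<k<b'}\frac1{c_k}+\sum_{a'\le k<b'}\frac1{\min(1,\tau_k,\chi_k)}\,.
$$
The path is {\it regular} if its roughness is finite on every step.
\end{definition}

These equations are the optimality conditions for the convex problem of minimizing $\sum|q_{k+1}-q_k|$ over $q_k\in B(s_k)$, with $q_a$ and $q_b$ fixed. Hence a path exists for every choice of endpoints. Regular paths are exactly the billiard trajectories with the given itinerary and endpoints which avoid tangencies and edges.

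For any path, a flight adjacent to a joint has $\tau_k\ge L/2$ and $\chi_k\ge1$, and its direction is within $C/L$ of that of the segment joining the two centers. It follows that $n_k\in\UU$ and $1/2\le c_k\le1$ at every joint. In particular, a path restricts to a path over any subword, and every path has roughness at most $4$ on a simple step.

\begin{lemma}[Exponential shadowing]\label{shadow}
Consider two paths over a word $u_0\cdots u_{N-1}$, and denote their differences by $\delta$. Let $D_j\in\{0,1,\dots,\infty\}$ be the number of steps separating $u_j$ from the nearest end at which the endpoints of the two paths differ. Then
\begin{equation}\label{energy}
\sum c_k|\delta q_k|^2+\sum\tau_k|\delta v_k|^2\le\theta^{D_j+2}\,,
\end{equation}
where the sums run over the interior collisions and the flights of $u_j$, and $c_k,\tau_k$ are taken from either path. At the two joints of $u_j$ we have $|\delta q_k|\le2\theta^{D_j/2}$.
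\end{lemma}

\begin{proof}
Put $Q_k^-=\langle\delta q_k,\delta v_{k-1}\rangle$ and $Q_k^+=\langle\delta q_k,\delta v_k\rangle$. If $|n|=1\ge|n'|$, then $2\langle n,n-n'\rangle\ge|n-n'|^2$. The equations of Definition~\ref{path} thus give
\begin{equation}\label{mono}
Q_k^+-Q_k^-\ge(c_k+c_k')|\delta q_k|^2\,,\qquad Q_{k+1}^--Q_k^+\ge\tfrac12(\tau_k+\tau_k')|\delta v_k|^2\,.
\end{equation}
Let $M_j$ be the maximum of $|Q^\pm|$ at the $j$th joint (only one sign occurs at an end). Always $M_j\le C/L$, and $M_j=0$ at an end where the endpoints agree. If the $j$th joint $k$ is interior, summing \eqref{mono} between the two neighboring joints gives
\begin{equation}\label{joint}
\tfrac12|\delta q_k|^2+\tfrac L4\bigl(|\delta v_{k-1}|^2+|\delta v_k|^2\bigr)\le M_{j-1}+M_{j+1}\,,
\end{equation}
whence $M_j\le\sqrt{2/L}\,(M_{j-1}+M_{j+1})$. By induction, $M_j\le\theta^{i+2}/4$ whenever the $j$th joint is at least $i$ steps away from each end where the endpoints differ. Now \eqref{energy} follows by summing \eqref{mono} over $u_j$, and the last claim follows from \eqref{joint} and $|\delta q_k|\le2$.
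\end{proof}

In particular, a regular path is determined by its word and its endpoints, and an orbit with infinitely many turns in both directions is determined by its itinerary.

\subsection{The global objects: Cuts of an orbit}

By Poincar\'e recurrence for $\mu$, almost every orbit with a turn has infinitely many turns in both directions. Number them by $\integer$, let $u_j$ be the step from turn $j$ to turn $j+1$, and let $\beta_j$ be the roughness of the orbit on $u_j$.

\begin{definition}[Windows and cuts]\label{cut}
Let $m_j$ be the least $m\ge0$ so that {\it some} path over $u_{j-m}\cdots u_{j+m}$ has roughness at most $\lambda^{m+1}$ on $u_j$. The word $u_{j-m_j}\cdots u_{j+m_j}$ is the {\it window} of $u_j$. A turn is a {\it cut} if it is not an interior joint of any window. A word lying between two consecutive cuts of some orbit is called {\it prime}.
\end{definition}

Simple steps have $m_j=0$. Since the orbit itself provides a path, $m_j\ge i\ge1$ implies $\beta_j>\lambda^i$. Next, $\beta_0^{1/2}$ is at most the sum of the square roots of its terms. By invariance of $\mu$ (Kac's tower over the set of turns) and \eqref{flux}, the integral of $\beta_0^{1/2}$ over the set of turns is at most $C$. Thus
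\begin{equation}\label{tail}
\mu(\text{turns with }m_j\ge i)\le C\lambda^{-i/2}\,,\qquad j\in\integer\,,\ i\ge1\,,
\end{equation}
and the turns which are not cuts have $\mu$-measure at most $C\lambda^{-1/2}$. Almost every orbit with a cut has infinitely many cuts in both directions.

For a word $W$, let $[W]$ be the set of cuts whose next steps spell $W$ and for which the last joint of $W$ is also a cut. Set $p(W)=\mu_\omega([W])$. In particular, $p(z)$ is the measure of the cuts on $B(z)$. The function $p$ is invariant under reversal of words.

\begin{remark}\label{local}
For a given $\omega$, the statement ``$m_j=m$'' only depends on $u_{j-m}\cdots u_{j+m}$. Hence the cuts to the right of a cut only depend on the steps to its right, and similarly on the left. In particular, a concatenation of primes decomposes into the same primes in every orbit for which its ends are cuts.
\end{remark}

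\section{The Lorentz gas as a reversible random walk}

\subsection{Statement of the main result}

\begin{theorem}[Transience and scaling limit at fixed density]\label{main}
For every $d\ge3$ and $\gamma\in(0,1/2)$ there exist $\rho_0,c_*>0$ with the following property. For each $\rho\in(0,\rho_0)$ there are an event $\EE$ with $\PPP(\EE)\ge1-\gamma$ and a constant $\sigma^2\in[c_*/\rho,\infty]$ so that:
\begin{enumerate}
\item[a)] Almost surely on $\EE$, we have $|X_t|\to\infty$.
\item[b)] If $\sigma<\infty$, then the finite-dimensional distributions of $(X_{nt}/\sqrt n)_{t\ge0}$ converge to those of Brownian motion with covariance $\sigma^2\,\mathrm{Id}$. This holds under every probability which is absolutely continuous with respect to $\PPP(\cdot\,|\,\EE)$.
\item[c)] If $\sigma=\infty$, then $|X_t|/\sqrt t\to\infty$ in probability on $\EE$.
\end{enumerate}
\end{theorem}

Some exceptional event is unavoidable, since the origin may be covered or enclosed by scatterers. Inspecting the two cases, we get:

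\begin{corollary}[No subdiffusion]
For $\rho<\rho_0$ and all $a>0$,
$$
\liminf_{t\to\infty}\frac{\EEE|X_t|^2}t\ge\frac{c_*}\rho\,,\qquad
\limsup_{t\to\infty}\PPP\bigl(|X_t|\le a\sqrt{t/\rho}\ \big|\ \EE\bigr)\le\Bigl(\frac{Ca}{\sqrt{c_*}}\Bigr)^d\,.
$$
If the first limit inferior is finite, then $\sigma<\infty$, and the central limit theorem b) holds.
\end{corollary}

\begin{remark}[What is not proved]\label{short}
We expect that $\sigma<\infty$. The proof shows that this holds if the jumps of the walk constructed below have a finite second moment, while Kac's lemma only gives the first moment. The missing estimate concerns orbits which travel far without a cut.
\end{remark}

\subsection{Basic toolbox (a determinant formula, distortion, and the exchange of two futures)}

For a regular path over $(s_a,\dots,s_b)$, let $P_k$ be the orthogonal projection onto $v_k^\perp$, and set
$$
\HH(\xi)=\sum_{a<k<b}2c_k|\xi_k|^2+\sum_{a\le k<b}\tau_k^{-1}|P_k(\xi_{k+1}-\xi_k)|^2\,,
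$$
where $\xi_k\perp n_k$ for $a<k<b$. The restriction $H$ of $\HH$ to $\xi_a=\xi_b=0$ is the Hessian of the length. In the endpoint coordinates, the Liouville measure of trajectories with this itinerary is
\begin{equation}\label{VV}
\D\mu_\omega=V\,\D q_a\,\D q_b\,,\qquad V=\frac1{\det H}\prod_{a\le k<b}c_kc_{k+1}\tau_k^{1-d}\,.
\end{equation}
Indeed, the mixed second derivative $A_k$ of $|q_{k+1}-q_k|$ along the two spheres has $|\det A_k|=c_kc_{k+1}\tau_k^{1-d}$, and $\D\mu_\omega=|\det A_a|\,\D q_a\,\D q_{a+1}$. Differentiating the reflection law at fixed $q_a$ gives $\partial q_{a+1}/\partial q_b=-(H^{-1})_{a+1,b-1}A_{b-1}$. Since $H$ is block tridiagonal, the minor complementary to this corner block is block triangular, so that $|\det\partial q_{a+1}/\partial q_b|=\prod_{a<k<b}|\det A_k|/\det H$.

Let the word be $u_0\cdots u_{N-1}$, and let $V_j$ be the density \eqref{VV} for the single step $u_j$. Let $K_j$ be the quadratic form on $\real^d\times\real^d$ obtained by minimizing the form $\HH$ of $u_j$ over its interior variables. Setting those variables to zero shows that $0\le K_j\le C/L$. Eliminating the interior variables of all steps gives
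\begin{equation}\label{factor}
V=\frac1{\det K}\prod_jV_j\,,\qquad K(\xi)=\sum_{0<j<N}2c_{(j)}|\xi_j|^2+\sum_{0\le j<N}K_j(\xi_j,\xi_{j+1})\,.
\end{equation}
Here $\xi_0=\xi_N=0$, the other $\xi_j$ are tangent to the sphere at the $j$th joint, and $c_{(j)}$ is the value of $c_k$ at that joint. To compare different paths, we extend $H$ and $K$ by the identity in the normal directions, which does not change their determinants. Then $K$ is block tridiagonal, with spectrum in $[1,3]$.

\begin{lemma}[Stability and distortion]\label{dist}
In the setting of Lemma~\ref{shadow}, assume that the first path has roughness $\beta\le2\lambda^{D_j+1}$ on $u_j$. Then the second has roughness at most $2\beta$ on $u_j$, and
$$
|\delta\log V_j|+\|\delta K_j\|\le C2^{-D_j}\,.
$$
\end{lemma}

\begin{proof}
Write $D=D_j$ and $\eta=(\beta\theta^{D+2})^{1/2}$. By the choice of $\lambda$,
\begin{equation}\label{small}
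\beta^4\eta\le C\theta^{(D+1)/4}\,.
\end{equation}
By \eqref{energy}, $|\delta v_k|\le\eta$ on all flights of $u_j$, and $|\delta q_k|\le\eta$ at its interior collisions. At the latter, $2c_kn_k=v_k-v_{k-1}$ changes by at most $2\eta$, so that $c_k'>0$, $|n_k'|=1$, and $|\delta c_k|\le\eta$. On flights not adjacent to a joint, $\tau_k$ and $\chi_k$ change by at most $2\eta$. On the two other flights, $\min(1,\tau_k,\chi_k)=1$ for both paths, and $|\delta\tau_k|/\tau_k\le C\eta$. Thus each $\tau_k$, each interior $c_k$, and each term of $\beta$ is multiplied by $1+O(\beta\eta)$. This proves the first claim.

The step has at most $\beta$ flights, and $c_k$ changes by $O(\theta^{D/2}+\eta)$ at its joints. Its extended Hessian satisfies $H\ge1/\beta$ and $\|\delta H\|\le C\beta^2\eta$. Hence $|\delta\log\det H|+\|\delta(H^{-1})\|\le C\beta^4\eta$. Finally, $K_j$ is a Schur complement $A-B^{tr}H^{-1}B$, where $A$ and $B$ only involve the two long flights, are bounded, and change by $O(\eta)$. We conclude by \eqref{small}.
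\end{proof}

Comparing an orbit with the path provided by Definition~\ref{cut}, we get
\begin{equation}\label{rough}
\beta_j\le2\lambda^{m_j+1}\le2\lambda^{D+1}\quad\text{if $D$ steps separate $u_j$ from a cut.}
\end{equation}

\begin{lemma}[Exchange of futures]\label{exch}
For almost every $\omega$, the following holds. Let $a,a',w,b,b'$ be possibly empty concatenations of primes so that $awb$ and $a'wb'$ are words. If $w$ has at least $n$ steps, then
$$
p(awb)\,p(a'wb')\le e^{\kappa_n}\,p(awb')\,p(a'wb)\,,\qquad\text{where }\kappa_n=C2^{-n/4}\,.
$$
\end{lemma}

\begin{proof}
Fix $N\ge1$, $x\in[awb]$, and $x'\in[a'wb']$. Adding $N$ steps on each side, we view $x$ and $x'$ as paths over words $\alpha awb\zeta$ and $\alpha'a'wb'\zeta'$, with endpoints $(q,r)$ and $(q',r')$. Let $y$ be a path over $\alpha awb'\zeta'$ with endpoints $(q,r')$, and let $y'$ be a path over $\alpha'a'wb\zeta$ with endpoints $(q',r)$.

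Over $\alpha aw$, the paths $x$ and $y$ have the same left endpoint, and the right end is a cut of $x$. By \eqref{rough}, Lemma~\ref{dist} applies to each step of $\alpha aw$. Similarly, it applies to $x'$ and $y$ over $wb'\zeta'$, and to the two corresponding pairs for $y'$. In particular, $y$ and $y'$ are regular.

We claim that
\begin{equation}\label{cross}
|\log V(x)+\log V(x')-\log V(y)-\log V(y')|\le\kappa_n\,.
\end{equation}
By \eqref{factor}, $\log V=\sum_j\log V_j-\sum_j\tr(\log K)_{jj}$, where
$$
\log K=\log2-\sum_{k\ge1}k^{-1}(1-K/2)^k\,,\qquad\|1-K/2\|\le1/2\,.
$$
The $j$th diagonal block of $(1-K/2)^k$ only depends on the entries of $K$ within distance $k$ of $j$. Consider a step or a joint lying $i$ steps to the left of the right end of $w$, and split the series at $k=i/2$. By Lemmas~\ref{shadow} and~\ref{dist}, its term in $\log V$ differs by at most $C2^{-i/2}$ between $x$ and $y$, and also between $x'$ and $y'$. We use this for all terms to the left of the middle of $w$. For the remaining terms we argue symmetrically, pairing $x$ with $y'$ and $x'$ with $y$. Summing over $i\ge n/2-1$ gives \eqref{cross}.

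We next make sure that the outer ends of the new words are turns of the orbits of $y$ and $y'$. Discard $x$ if the flight preceding $\alpha$, or the flight following $\zeta$, is longer than $2^N$ or has $c_k<2^{-N}$ at one of its ends. Do the same for $x'$. By invariance of $\mu$ and the Borel--Cantelli lemma, the discarded measure tends to $0$ as $N\to\infty$. At their common endpoint, the velocities of $x$ and $y$ differ by at most $\theta^{N/2}$. The impact parameter of the preceding flight thus changes by at most $C2^N\theta^{N/2}<4^{-N}/2$, so that this flight starts on the same ball. (It is unobstructed by Definition~\ref{turn}.) The three other ends are treated in the same way.

Consequently, the orbits of $y$ and $y'$ determine their words, and $(x,x')\mapsto(y,y')$ is injective. In endpoint coordinates this map permutes the variables. By \eqref{VV} and \eqref{cross}, it multiplies $\mu_\omega\otimes\mu_\omega$ by at least $e^{-\kappa_n}$.

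Let $[W]_N$ be the set of turns whose next steps spell $W$, and so that no window contained in $W$ extended by $N$ steps on each side has an end of $W$ as an interior joint. These sets have finite measure and decrease to $[W]$. By Remark~\ref{local}, $y\in[awb']_N$ and $y'\in[a'wb]_N$. It remains to let $N\to\infty$.
\end{proof}

\subsection{Renewals and conductances}

\begin{proposition}[An exact reversible walk]\label{renew}
For almost every $\omega$, one can mark at random some of the cuts, called renewals, by a rule which commutes with the dynamics, with time reversal, and with translations, so that:
\begin{enumerate}
\item[i)] Almost every orbit with a cut has infinitely many renewals in both directions.
\item[ii)] Given a renewal on $B(z)$, the marked past and future itineraries are independent.
\item[iii)] The centers $Z_n$ at successive renewals form a Markov chain, with transition probabilities proportional to symmetric conductances $\cond(z,z')$. Here $\cond(z,z')$ is the measure of renewals on $B(z)$ whose next renewal is on $B(z')$.
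\item[iv)] We have $\cond(z,z')\ge C^{-1}\sum_wp(w)$, the sum running over the primes from $z$ to $z'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(w_i)_{i\in\integer}$ be the sequence of primes of an orbit with a cut at time $0$, between $w_{-1}$ and $w_0$. For $i<j$ put
$$
\phi_{ij}=\log\frac{p(w_i\cdots w_j)\,p(w_{i+1}\cdots w_{j-1})}{p(w_i\cdots w_{j-1})\,p(w_{i+1}\cdots w_j)}\,.
$$
Two applications of Lemma~\ref{exch} give $|\phi_{ij}|\le\kappa_{j-i-1}$. If $a=w_{-m}\cdots w_{-1}$ ends at $z$ and $b=w_0\cdots w_{n-1}$ starts there, telescoping gives
$$
p(ab)=\frac{p(a)p(b)}{p(z)}\exp\sum_{-m\le i<0\le j<n}\phi_{ij}\,.
$$
Also, $p(ab)>0$ whenever $p(a)p(b)>0$, again by Lemma~\ref{exch}. The series $\Phi=\sum_{i<0\le j}\phi_{ij}$ converges uniformly, since $\kappa=\sum_n(n+1)\kappa_n\le C$. Hence, on the set of cuts on $B(z)$, the law of the itinerary is $p(z)e^\Phi\,P_z^-\otimes P_z^+$, where $P_z^\mp$ are the normalized laws of the past and of the future.

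Given the orbit, declare the intervals $[i,j]$ with $i<j$ to be {\it open} independently, with probabilities $1-\exp(-\phi_{ij}-\kappa_{j-i-1})$. The cut between $w_{n-1}$ and $w_n$ is a renewal if no open interval has $i<n\le j$. The conditional probability of a renewal at time $0$ is $e^{-\Phi-\kappa}$, which cancels the factor $e^\Phi$. The states of the intervals on either side of $0$ only depend on the primes on that side, and, given a renewal at $0$, they determine the other renewals on that side. This proves ii).

The first return map to renewals preserves the measure, so ii) implies the Markov property. Time reversal exchanges $\cond(z,z')$ and $\cond(z',z)$, which proves iii). Any two given cuts are both renewals with conditional probability at least $e^{-4\kappa}$, which proves iv). Finally, having infinitely many future renewals is a tail event for the intervals. Its conditional probability is at least $e^{-2\kappa}$ by Fatou's lemma, so it equals $1$. The same holds in the past.
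\end{proof}

\subsection{Comparison with the lattice}

Being a cut depends on the whole environment, and we have no mixing estimate for the conductances. We shall get around this by bounding their negative moments on a graph which is defined locally.

Let $b_0=20d\,e_1$ and $b_i=b_0+e_i$ for $1\le i\le d$. Call a pair of centers $(z,y)$, with $z\in\Lambda_x$ and $y\in\bigcup_{i=0}^d\Lambda_{x+b_i}$, {\it obstructed} if $z\nearrow y$ fails. This requires a third center within distance $3$ of $[z,y]$, which has probability at most $C\rho h=C\varepsilon$.

\begin{definition}[Good sites and cores]
A site $x\in\integer^d$ is {\it good} if each of the cubes $\Lambda_x,\Lambda_{x+b_0},\dots,\Lambda_{x+b_d}$ contains between $0.9\nu$ and $1.1\nu$ centers, and at most $\nu^2/100$ pairs with $z\in\Lambda_x$ are obstructed. Its {\it core} $A_x$ is the set of centers in $\Lambda_x$ which are the first member of at most $\nu/10$ obstructed pairs. A {\it core step} is a simple step $(z,y,z')$ with $z\in A_x$, $z'\in A_{x'}$, and $y\in\bigcup_i\Lambda_{x+b_i}$, where $x,x'$ are good and $|x-x'|\le1$.
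\end{definition}

We have $|A_x|\ge0.8\nu$. Since $\Lambda_{x+b_i}=\Lambda_{(x+e_i)+b_0}$, any $z\in A_x$ and $z'\in A_{x'}$ as above are joined by at least $\nu/2$ core steps.

Goodness has a range of dependence bounded in terms of $d$. By the inequalities of Markov and Chebyshev, a site is good with probability at least $1-C\varepsilon$, if $\rho$ is small given $\varepsilon$. For small $\varepsilon$, Peierls' argument and the connectedness of outer boundaries \cite{DP,Ti} give the following standard facts, uniformly in small $\rho$. The good sites have a unique infinite cluster $\CC$, and $\PPP(0\in\CC)\to1$ as $\varepsilon\to0$. Let $x^*$ be the point of $\CC$ nearest to $x$, with ties broken lexicographically. Let $r_x$ be the least $r$ so that, for each neighbor $x'$ of $x$, the sites $x^*$ and $x'^*$ are joined by a path of $\CC$ staying within distance $r$ of $x$. Then $r_x$ has an exponential tail.

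In the next two lemmas, constants may also depend on $\varepsilon$, but not on $\rho$.

\begin{lemma}[Negative moments]\label{neg}
For good $x$, put $W_x=\nu^{-5}\sum_up(u)^{-1}$, summing over the core steps starting in $A_x$. Put $W_x=0$ for the other sites. Then $\EEE W_0^2\le C$.
\end{lemma}

\begin{proof}
For a core step $u$ and $m\ge1$, let $G_m(u)$ be the set of collisions whose itinerary spells $u$, preceded and followed by $m$ core steps. Each core center begins, and ends, at least $\nu^2/4$ core steps. All paths over words of core steps are regular, and they have $V_j\ge h^{-2(d-1)}/C\ge\nu^{-2}/C$. By \eqref{VV} and \eqref{factor}, there is $a=a(d,\varepsilon)\in(0,1)$ so that
$$
\mu_\omega(G_m(u))\ge2a^m\nu^{-2}\,.
$$
On $G_m(u)$, the steps $u_j$ with $|j|<m$ are simple. If a point of $G_m(u)$ is not in $[u]$, then $m_j\ge|j|$ for some $|j|\ge m$. The sets $G_m(u)$ are disjoint for distinct $u$, so \eqref{tail} gives
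$$
\EEE\sum_u\mu_\omega\bigl(G_m(u)\setminus[u]\bigr)\le C\nu\lambda^{-m/2}\,,
$$
where $u$ ranges over the core steps starting in $\Lambda_0$. The expected number of those with $\nu^2p(u)<a^m$ is therefore at most $C\nu^3(a\sqrt\lambda)^{-m}$. There are at most $C\nu^3$ such steps in all. If $\rho$ is so small that $\sqrt\lambda\ge2a^{-3}$, summing over $m$ gives $\EEE\,\nu^{-3}\sum_u(\nu^2p(u))^{-2}\le C$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

In particular, every core step is a prime of positive measure. By Proposition~\ref{renew}~iv), all the cores $A_x$ with $x\in\CC$ lie in a single connected component $\ZZ$ of the graph $\{\cond>0\}$. For a function $f$ on $\ZZ$, let $\bar f(x)$ be its average over $A_{x^*}$, and set
$$
\DD_y(f)=\nu^{-1}\sum_{z\in\ZZ\cap\Lambda_y}\ \sum_{|z'-z|\le dh}\cond(z,z')\,|f(z')-f(z)|^2\,.
$$

\begin{lemma}[Coarse gradients]\label{grad}
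There are jointly stationary random variables $\Gamma(x,y)\ge0$, with $\sum_y\|\Gamma(0,y)\|_{L_2}\le C$, so that for all $f$ and all neighbors $x,x'\in\integer^d$,
$$
|\bar f(x')-\bar f(x)|\le\sum_y\Gamma(x,y)\,\DD_y(f)^{1/2}\,.
$$
\end{lemma}

\begin{proof}
Assume first that $x,x'\in\CC$. For $z\in A_x$ and $z'\in A_{x'}$, Proposition~\ref{renew}~iv) and the inequality between arithmetic and harmonic means give $\cond(z,z')^{-1}\le C\nu^{-2}\sum_up(u)^{-1}$, summing over the core steps from $z$ to $z'$. Hence
$$
|\bar f(x')-\bar f(x)|^2\le C\nu^{-4}\Bigl(\sum_{z,z'}\cond(z,z')^{-1}\Bigr)\,\nu\DD_x(f)\le CW_x\DD_x(f)\,.
$$
In general, we sum along a simple path from $x^*$ to $x'^*$, and we take $\Gamma(x,y)=CW_y^{1/2}\,1_{|y-x|\le r_x}$. By Lemma~\ref{neg}, $\|\Gamma(0,y)\|_{L_2}\le C\,\PPP(r_0\ge|y|)^{1/4}$, which is summable.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We first start the particle at a uniform point of $\Lambda_0$, which does not change the law of its displacement. Let $\EE_0$ be the event that the orbit has a cut on a ball with center in $\ZZ$. By Proposition~\ref{renew}~iv), all cuts of almost every such orbit have their centers in $\ZZ$.

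\smallskip

{\it The probability of $\EE_0$.} We use the Boltzmann--Grad limit \cite{Ga,Sp} (see also \cite{LT}): As $\rho\to0$, any fixed number of flights, rescaled by $\rho$, converge in law to those of a Markov process with independent exponential lengths, whose directions have transition density proportional to $|v-v'|^{3-d}$. Given these flights, the centers which were not hit form a Poisson process outside their $1$-neighborhood. In the limit, no two flights are parallel, and no vertex lies on a flight of which it is not an end. So, asymptotically, a flight of rescaled length $t$ satisfies the last requirement in the definition of $\nearrow$ with probability $e^{-Ct}$, independently of the other flights. The transition density is bounded below. We can thus choose $n=n(d,\gamma)$ so that, for all small $\rho$, one of the first $n$ collisions is a turn with probability at least $1-\gamma/2$.

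The $k$th collision has a density with respect to $\mu$ which is bounded in $L_2(\mu)$, uniformly in $k$ and $\rho$, since it is proportional to a shift of $\tau_0$. The turns which are not cuts have measure at most $C\lambda^{-1/2}$. The collisions whose center is not in $\bigcup_{x\in\CC}A_x$ have measure tending to $0$ with $\varepsilon$, uniformly in small $\rho$. (A good cube contains at most $10/\nu$ times as many centers outside its core as there are obstructed pairs.) Choosing first $\varepsilon$ and then $\rho_0$, we get $\PPP(\EE_0)\ge1-\gamma$. From now on, $\varepsilon$ is fixed and $C$ may depend on it.

\smallskip

{\it Transience.} Since $d\ge3$, there is a unit flow of finite energy from $0$ to infinity on $\integer^d$ (see \cite[Chapter 2]{LP}). Let $\vartheta(x)$ be the sum of its absolute values on the edges at $x$, so that $\vartheta\in\ell_2$. If $f$ has finite support, then so does $\bar f$, by the tail bound on $r_x$. Pairing the flow with the gradient of $\bar f$ and using Lemma~\ref{grad}, we find
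$$
|\bar f(0)|^2\le\Xi\sum_y\DD_y(f)\,,\qquad\Xi=\sum_y\Bigl(\sum_x\vartheta(x)\Gamma(x,y)\Bigr)^2\,.
$$
By the inequalities of Minkowski and Young, $\EEE\,\Xi\le C\|\vartheta\|_{\ell_2}^2$, so $\Xi<\infty$ almost surely. If the walk on $\ZZ$ were recurrent, the probabilities of hitting a fixed vertex before leaving larger and larger finite sets would be finitely supported functions, tending pointwise to $1$, with Dirichlet energy tending to $0$. This contradicts the last display, so the walk is transient.

Fix $\omega$. Almost every marked orbit in $\EE_0$ thus has a last renewal on $B(z)$, for some $z\in\ZZ$. The set of these last renewals is wandering: Its iterates are disjoint. Hence the integral over this set of the number of visits to any set $A$ of collisions is at most $\mu_\omega(A)$. The collisions whose next flight meets a given ball of $\real^d$ have finite measure. This proves that $|X_t|\to\infty$ on $\EE_0$.

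\smallskip

{\it The walk seen from the particle.} Let $\varpi$ be the $\mu$-measure of the renewals in $\ZZ$, and let $\bP$ be the normalized measure on them. Under $\bP$, the pairs $\hat\omega_n=(\omega,Z_n)$, taken modulo $h\integer^d$, form a stationary reversible Markov chain. It is ergodic, because an invariant function is constant on the connected graph $\ZZ$, and is then a translation-invariant function of $\omega$. By Proposition~\ref{renew}~ii), the first return map to these renewals is ergodic as well. Its mean return time satisfies $\bar t\le C/(\rho\varpi)$ by Kac's lemma.

Let $\QQQ$ be the stationary law of the marked flow conditioned on $\EE_0$. Let $z(t)$ be the center at the last renewal before time $t$. Under $\QQQ$, the distance from the particle to $z(t)$ has a law which does not depend on $t$. The number of renewals in $[0,t]$ is almost surely asymptotic to $t/\bar t$.

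Put $\Delta=Z_1-Z_0$ and $\nabla\varphi=\varphi(\hat\omega_1)-\varphi(\hat\omega_0)$. Define
$$
S_M=\inf_\varphi\bE\bigl[|\Delta+\nabla\varphi|^2\,1_{|\Delta|\le M}\bigr]\,,\qquad S=\sup_MS_M\le\bE|\Delta|^2\,,
$$
where $\varphi$ is bounded and $\real^d$-valued. We show that b) holds if $S<\infty$, and that c) holds if $S=\infty$.

\smallskip

{\it The case $S<\infty$.} Let $\mathcal G_M$ be the closure of the gradients in $L_2(\{|\Delta|\le M\},\bP)$. Let $\Psi_M\in\Delta+\mathcal G_M$ be the element of minimal norm, extended by zero. It is antisymmetric, it is orthogonal to all gradients, and $\bE|\Psi_M|^2\le S$. Let $\Psi$ be a weak limit point as $M\to\infty$. Then $\Psi$ is antisymmetric and orthogonal to all gradients, so that $\bE[\Psi\,|\,\hat\omega_0]=0$. Moreover, the restriction of $\Psi-\Delta$ to $\{|\Delta|\le M\}$ lies in $\mathcal G_M$ for every $M$. The sums of $\Psi$ around cycles of $\ZZ$ therefore vanish, and $\Psi=\psi(Z_1)-\psi(Z_0)$ for a function $\psi$ on $\ZZ$ which is defined up to an additive constant.

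The process $\psi(Z_n)-\psi(Z_0)$ is a martingale with stationary ergodic square integrable increments. It satisfies the functional central limit theorem \cite[Section 18]{Bi}, and this remains true under every probability absolutely continuous with respect to $\bP$ \cite{Zw}. Changing time, $\psi(z(nt))-\psi(z(0))$, divided by $\sqrt n$, converges to Brownian motion with covariance $\Sigma=\bE[\Psi\Psi^{tr}]/\bar t$, under every probability absolutely continuous with respect to $\QQQ$.

We now show that $g(z)=\psi(z)-z$ is negligible. Lemma~\ref{grad} gives
\begin{equation}\label{L1}
\EEE|\bar f(e_i)-\bar f(0)|\le C\bigl(\varpi\,\bE\bigl[|f(Z_1)-f(Z_0)|^2\,1_{|\Delta|\le dh}\bigr]\bigr)^{1/2}
\end{equation}
for every $f$ with translation-covariant increments. Given $\eta>0$, we can thus find a bounded $\varphi$ so that $g'=g-\varphi$ satisfies $\EEE|\bar g'(e_i)-\bar g'(0)|\le\eta^2$ for all $i$. Let $\MM_x$ be the supremum, over cubes centered at $x$, of the average modulus of the lattice gradient of $\bar g'$. Wiener's maximal ergodic inequality gives $\PPP(\MM_0>\eta)\le C\eta$. Summing the $\ell_1$ Poincar\'e inequality over dyadic cubes around $x$ and $y$ gives the pointwise bound (cf.~\cite{Ha})
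$$
|\bar g'(x)-\bar g'(y)|\le C|x-y|(\MM_x+\MM_y)\,.
$$
For $z\in\ZZ\cap\Lambda_x$, the difference $g(z)-\bar g'(x)$ is a finite function of $(\omega,z)$ modulo $h\integer^d$. Under $\QQQ$, the environment seen from the cube of $z(t)$ has a law which is independent of $t$ and absolutely continuous with respect to $\PPP$. It follows that for each $\eta'>0$ there is $A<\infty$ so that
$$
\QQQ\bigl(|g(z(t))-g(z(0))|>\eta'|z(t)-z(0)|+A\bigr)\le\eta'\,,\qquad\forall t\,.
$$
Since $(\psi(z(t))-\psi(z(0)))/\sqrt t$ is tight, we conclude that
$$
t^{-1/2}\bigl(X_t-\psi(z(t))+\psi(z(0))\bigr)\to0\quad\text{in probability.}
$$
This proves b), with covariance $\Sigma$.

To bound $\Sigma$ from below, note that $\bar g(e_1)-\bar g(0)$ has mean zero, because by \eqref{L1} it is an $L_1$ limit of increments of bounded stationary fields. The barycenter of $A_{x^*}$ differs from $hx$ by an integrable stationary field. Hence $\EEE(\bar\psi(e_1)-\bar\psi(0))=he_1$, and \eqref{L1} gives $h^2\le C\varpi\,\bE|\Psi|^2$. Thus
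$$
\tr\Sigma=\bE|\Psi|^2/\bar t\ge\rho h^2/C=\varepsilon^2/(C\rho)\,.
$$

\smallskip

{\it The case $S=\infty$.} The minimization splits over coordinates, so the supremum is infinite for some coordinate, say the $j$th. For $u\ne0$, reversibility implies that
$$
T_uf(\hat\omega_0)=\bE\bigl[e^{iu\Delta_j}f(\hat\omega_1)\,\big|\,\hat\omega_0\bigr]
$$
is a self-adjoint contraction. We claim that the spectral measure of $(1-T_u)/u^2$ for the vector $1$ escapes to infinity as $u\to0$. If not, then along a sequence $u\to0$, the spectral projections $f_u$ of $1$ onto a fixed interval $[0,R]$ satisfy $\|f_u\|\le1$, $\langle f_u,1\rangle\to a>0$, and
$$
\bE\bigl|e^{iu\Delta_j}f_u(\hat\omega_1)-f_u(\hat\omega_0)\bigr|^2=2\langle(1-T_u)f_u,f_u\rangle\le2Ru^2\,.
$$
Then $\nabla f_u\to0$ in $L_1$, so $f_u\to a$ weakly, by ergodicity. On $\{|\Delta|\le M\}$, the function $u^{-1}(e^{iu\Delta_j}-1)f_u(\hat\omega_1)$ converges weakly to $ia\Delta_j$. So $u^{-1}\nabla f_u$ is bounded there, and it has a weak limit point $G$ in the closure of the gradients, with $\|G+ia\Delta_j\|^2\le2R$. Taking imaginary parts bounds the $j$th part of $S_M$ by $2R/a^2$ for all $M$, which is a contradiction.

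For $y\in[-1,1)$ we have $|n^{-1}\sum_{k<n}y^k|\le\min(1,2/(n(1-y)))$. Also, $\langle T_u^k1,1\rangle$ is the characteristic function of the $j$th coordinate of $Z_k-Z_0$. By the claim, $n^{-1}\sum_{k<n}\langle T_{u/\sqrt n}^k1,1\rangle\to0$ for each $u\ne0$. Integrating against a Fej\'er kernel, we see that for each $R$ the proportion of $k<n$ with $|Z_k-Z_0|\le R\sqrt n$ tends to $0$ in probability. By the ergodic theorem, the return times exceeding a large constant fill an arbitrarily small proportion of $[0,t]$. Therefore
\begin{equation}\label{cesaro}
\frac1t\int_0^t\QQQ(|X_s|\le R\sqrt t)\,\D s\to0\,,\qquad\forall R\,.
\end{equation}

It remains to remove the time average. Put $a_R(s,s')=\bP(|X_s-X_{-s'}|\le R\sqrt t)$. Under $\QQQ$, the renewal times form a stationary point process with intensity $1/\bar t$, Palm measure $\bP$, and gaps larger than $1$. Applying the Palm formula to the renewals in $[0,t]$, and then to those in $[s,s+1]$, gives
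\begin{align}
\label{palm1}\QQQ(|X_t|\le R\sqrt t)&\le o(1)+\frac2t\int_0^ta_R(s,t-s)\,\D s\,,\\
\label{palm2}a_R(s,s)&\le\bar t\ \QQQ(|X_{2s}|\le R\sqrt t+2)\,.
\end{align}
A trajectory minimizes length for its itinerary and its endpoints. So two trajectories with the same future itinerary reach their $k$th collisions at times differing by at most $4$, and they stay within distance $6$ of each other. Hence, up to a bounded error, $X_s$ is a function of $\omega$ and the future itinerary, and $X_{-s}$ is the same function of $\omega$ and the reversed past. Given $\hat\omega_0$, these two processes are independent and have the same law, by Proposition~\ref{renew}. Partitioning $\real^d$ into cubes of side $\sqrt t$ and using the Cauchy--Schwarz inequality, we get, for large $t$,
$$
a_R(s,s')\le C_R\,a_{\sqrt d+1}(s,s)^{1/2}\,.
$$
With \eqref{cesaro}, \eqref{palm1}, and \eqref{palm2}, this gives $\QQQ(|X_t|\le R\sqrt t)\to0$, which is c).

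\smallskip

{\it Conclusion.} Let $\EE$ be the set of initial velocities and environments, seen from the starting point, for which $\EE_0$ has positive conditional probability. Then $\PPP(\EE)\ge1-\gamma$. Every probability absolutely continuous with respect to $\PPP(\cdot\,|\,\EE)$ is the projection of one which is absolutely continuous with respect to $\QQQ$, so the above conclusions hold on $\EE$. In the case $S<\infty$, let $O$ be a rotation. Since $\gamma<1/2$, the event $\EE\cap O\EE$ has positive probability, and conditioning on it shows that $\Sigma=O\Sigma O^{tr}$. Thus $\Sigma=\sigma^2\,\mathrm{Id}$, with $\sigma^2\ge c_*/\rho$. In the case $S=\infty$, we set $\sigma=\infty$. \qed

\end{document}
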